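# Flexible Central Configurations of the Newtonian $n$-body Problem: From Finiteness to Universality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Arbitrarily many bodies of a Newtonian central configuration can move independently of one another. For each $k$ we construct a family of central configurations of equal masses, in a space of large dimension, along which $k$ of the bodies take every shape close to the regular simplex. The finiteness conjecture of Chazy and Wintner therefore fails, in one fixed dimension, for every large number $n$ of equal masses. If the dimension of space is not restricted, the dimension of the set of central configurations grows at least linearly with $n$. The planar and spatial cases are not decided.

## 0. Introduction

Central configurations are the limit shapes of collisions and the shapes of homothetic motions. Chazy [Ch] and Wintner [W] expected that, for given positive masses, they form finitely many similarity classes. The planar case is Smale's sixth problem [Sm].

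The question appears twice in Chenciner's account [C] of action minimization. The identification of some symmetric minimizers depends on a finiteness hypothesis. Moreover, Marchal's averaging argument has to be preceded by a blow-up because continuous families of central configurations might exist. The other difficulty mentioned there, infinite spin, has been removed by Wang and Yu [WY].

The available evidence points towards finiteness. In the plane it holds for four bodies (Hampton and Moeckel [HM]), and for five bodies outside a set of masses of codimension two (Albouy and Kaloshin [AK]). Recent preprints treat all positive masses for five bodies [CT], [LL1], [T1] and for six bodies [T2], and generic masses for any number of bodies [LL2]. In dimension $n-2$, generic finiteness is due to Moeckel [Mo1]. The continuous families in the literature leave the Newtonian setting: that of Roberts [R] has a negative mass, and those of Nurowski [N] belong to polynomial potentials.

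We let the dimension of space be arbitrary, as in [AC] and [Mo2]. The equations of central configurations then impose no relation at all on the mutual distances of a subsystem.

**Notations.** Distinct bodies $\vec q_a$ with masses $m_a$ and mutual distances $r_{ab}$ form a *central configuration* if, for some $w>0$,
$$\sum_{b\ne a}m_b\,(r_{ab}^{-3}-w)(\vec q_b-\vec q_a)=0\qquad\text{for all }a.\tag{1}$$
The usual multiplier is $w\sum m_a$. To a distance $r$ we attach the *letter*
$$\ell(r)=(x,y)=\Bigl(\frac{r^2-1}{2},\ \frac{1-r^{-3}}{3}\Bigr).$$
If $v$ belongs to a $\mathbb Q$-vector space $V$, then $v^2$ means $v\otimes v\in\operatorname{Sym}^2V$. The *moment* of a matrix $P$ with entries in $V$ is $\sum_{i,i'}P_{ii'}^2$. Expressions quadratic in $v$ are extended linearly to $\operatorname{Sym}^2V$.

## 1. The finiteness problem

**Question.** For given positive masses, are there only finitely many central configurations up to similarity? If not, how freely can their bodies move?

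**Theorem.** *For every $k\ge2$ there exist an integer $n$ and a neighbourhood $\mathcal U$ of the regular simplex with unit edges, in the space of isometry classes of configurations of $k$ points, with the following property. Each element of $\mathcal U$ is formed by the first $k$ bodies of a central configuration of $n$ equal masses in $\mathbb R^n$. The mutual distances of this central configuration are analytic functions on $\mathcal U$, and distinct elements of $\mathcal U$ give non-similar labelled configurations.*

Equation (1) says that a Gram matrix, linear in the $r_{ab}^2$, is annihilated by a stress matrix, linear in the $r_{ab}^{-3}-w$ (see [AC], [Mo2]). Families of symmetric matrices with $G\ge0$ and $SG=0$ are easy to write down. The difficulty is that corresponding entries must come from the same distance, that is, they must form letters.

In 3.2 we show that this can be arranged by taking many copies and changing the basis, provided the moment of the family is proportional to the covariance of a finite list of letters. This is a result in the spirit of the asymptotic existence of orthogonal designs [GK]. The list of letters comes from an identity between rational functions of one variable, which we prove first. Its proof uses duality and an order unit, a classical method for positivity certificates (compare [H]).

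**Remark.** The proof gives no estimate of $n$ and no counterexample in $\mathbb R^2$ or $\mathbb R^3$.

## 2. One variable as a model

Let $\mathcal O\subset\mathbb Q(t)$ be the ring of functions regular at $0$, and let $\mathfrak m$ be its maximal ideal. Put
$$V=\{(x,y)\in\mathfrak m\times\mathfrak m:\ x-y\in\mathfrak m^2\}.$$
If $r\in1+\mathfrak m$, then $\ell(r)\in V$. We call *elementary* the tensors
$$(f,f)^2,\qquad (g,0)^2,\qquad(0,h)^2,\qquad K_t(g,h)=(g,t^2h)^2+2(tg,-th)^2+(t^2g,h)^2,$$
where $f\in\mathfrak m$ and $g,h\in\mathfrak m^2$. Let
$$T_0=\sum_{i=1}^3(t^i,t^i)^2+\sum_{i=2}^3\bigl((t^i,0)^2+(0,t^i)^2\bigr).$$

**Proposition 1.** *There are finitely many $r_e\in1+\mathfrak m$ and positive rationals $k_e$ such that $\sum k_er_e'(0)=1$ and $\sum k_e\ell(r_e)^2-T_0$ is a nonnegative rational combination of elementary tensors.*

We suppose that this is false and derive a contradiction.

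### 2.1 The dual form

By assumption, $(T_0,1)$ is not in the convex cone of $\operatorname{Sym}^2V\oplus\mathbb Q$ generated by the $(\ell(r)^2,r'(0))$ and the $(-T,0)$ with $T$ elementary. By Zorn's lemma, enlarge this cone to a cone $\mathcal C$ that is maximal among those missing $(T_0,1)$.

For every vector $v$, one of $\pm v$ lies in $\mathcal C$. Otherwise $(T_0,1)$ would lie both in $\mathcal C+\mathbb Q_+v$ and in $\mathcal C-\mathbb Q_+v$, hence in $\mathcal C$. The quotient by $\mathcal C\cap-\mathcal C$ is therefore a totally ordered $\mathbb Q$-vector space $\Lambda$. We obtain a linear map $\Phi:\operatorname{Sym}^2V\to\Lambda$ and an element $\mu\in\Lambda$ such that
$$\Phi(\ell(r)^2)+r'(0)\mu\le0,\qquad \Phi(T)\ge0\ \ (T\text{ elementary}),\qquad\Phi(T_0)+\mu>0.\tag{2}$$

We regard $\Phi$ as a quadratic form on $V$, with polar form $\langle\ ,\ \rangle$. For $g,h\in\mathfrak m^2$ put
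$$Q_1(g)=\Phi(g,0),\qquad Q_2(h)=\Phi(0,h),\qquad B\bigl(g(t)h(s)\bigr)=\langle(g,0),(0,h)\rangle .$$
The forms $Q_1,Q_2$ are nonnegative, so Lagrange's identity gives $Q_i(\sum a_jg_j)\le(\sum a_j^2)\sum Q_i(g_j)$. Since $\Phi(K_t(\kappa g,\pm h))\ge0$, we have, for every rational $\kappa>0$,
$$\bigl|B\bigl((t-s)^2g(t)h(s)\bigr)\bigr|\le\kappa\sum_{i=0}^2Q_1(t^ig)+\kappa^{-1}\sum_{i=0}^2Q_2(t^ih).\tag{3}$$

### 2.2 A normal form

For $(x,y)\in V$ write $c=x'(0)$, $g=x-ct$, $h=y-ct$ and $u=g/t^2$. Define
$$R(g,h)=B\Bigl(t^2\bigl[u(t)-u(s)-(t-s)u'(s)\bigr]h(s)\Bigr).$$
The difference $\Phi(x,y)-Q_1(g)-Q_2(h)-2R(g,h)$ depends linearly on $(c^2,cg,ch,gh,g'h)$, hence on $(xy,x'y,cx,cy)$.

Call a tensor *exact* if the associated function $x'y$ has a rational primitive. On exact tensors define
$$J=\Bigl(xy,\ \int_0^tx'y,\ cx,\ cy\Bigr)\in\mathcal O^4,$$
and let $\mathcal J$ be the image of $J$. There is a linear map $\lambda:\mathcal J\to\Lambda$ such that, on exact tensors,
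$$\Phi=Q_1(g)+Q_2(h)+2R(g,h)+\lambda\circ J.\tag{4}$$

Let $\mathcal A\subset\mathcal O$ be the ring of functions bounded on $\mathbb R$. Extend $\lambda$ by zero on a complement of $\mathcal J\cap\mathcal A^4$ in $\mathcal A^4$, and then arbitrarily to $\mathcal O^4$. Its four components are denoted by $\lambda_0,\dots,\lambda_3$. Squares of letters are exact, because
$$6xy=r^2+r^{-3}-r^{-1}-1,\qquad 6\int_0^tx'y=r^2+2r^{-1}-3.\tag{5}$$

A *denominator* is a nonconstant $D\in\mathbb Q[t]$ with no real root and with $D(0)=1$. Put $E(D)=\{P/D:\deg P\le\deg D\}$ and
$$[D]_i=\sum_{j=2}^{\deg D+3}Q_i(t^j/D),\qquad |D|_i=\sum_{j=0}^{\deg D}|\lambda_i(t^j/D)|,$$
$$\|D\|=[D]_1+[D]_2+\sum_{i=0}^3|D|_i+|\mu|.$$

Below, $C$ denotes positive rational constants. Each of these quantities at $D$ is at most $C$ times the same quantity at $DD'$. If $D$ and $D'$ are coprime, partial fractions bound its value at $DD'$ by $C$ times the sum of its values at $D$ and $D'$.

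Suppose $x\in E(D)$ and $y\in E(D')$. The kernel defining $R$ is divisible by $t^2s^2(t-s)^2$, has denominator $D(t)D(s)^2D'(s)$, and grows at most cubically in each variable. Hence (3) gives
$$|R(g,h)|\le C\bigl(\kappa[D]_1+\kappa^{-1}[D^2D']_2\bigr).\tag{6}$$
All these constants are locally uniform in the coefficients of the polynomials involved.

### 2.3 Bounding poles by other poles

For non-real $z\in\mathbb Q(i)$ let $\rho_z=(1-t/z)(1-t/\bar z)$.

**Lemma.** *Let $Z_0$ be a denominator and let $\Delta$ be an open disc in the upper half-plane. There is a product $D$ of distinct $\rho_z$, with $z\in\Delta$, such that $\|Z\|\le C\|D^7\|$ for all denominators $Z$ of the same degree as $Z_0$ and close enough to it.*

**Proof.** Shrink $\Delta$ so that it contains no root of $Z_0$, and let $\mathfrak A=\mathbb R[t]/(Z_0^3)$. We use *test functions* $v=\prod\rho_z^{\pm1}$, with distinct $z\in\Delta$.

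We claim that, for test functions of any prescribed even degree, the pairs $(v\bmod Z_0^3,\ v'(0))$ are dense in $\mathfrak A^*\times\mathbb R$. This group is connected, since $Z_0$ has no real root. Its Lie algebra is $t\mathbb R[t]/(t^2Z_0^3)$. By partial fractions, the functions $\partial_z\log\rho_z=t/(z(z-t))$, $z\in\Delta$, span its complexification. The ratios $\rho_z/\rho_{z'}$, with arbitrary $z,z'\in\Delta$, thus generate an open subgroup, which is the whole group. A small perturbation makes the roots distinct and rational. This proves the claim.

*(i) Zeros at $Z$.* Take $r=Zv$ with $\deg v=-\deg Z$. Let $P_1/Z$ and $P_3/Z^3$ be the polar parts of $r^{-1}$ and $r^{-3}$ at the roots of $Z$. Thus $P_j\equiv v^{-j}\bmod Z^j$.

Consider a real linear form that is nonnegative on all vectors $(a\bmod Z_0,\ a^3,\ ca^3)$, with $a\in\mathfrak A^*$ and $c\in\mathbb R$. It vanishes on them, because $a$ can be replaced by $-a$. It is then zero, as one sees by rescaling $a$ and $c$ and noting that the cubes form an open set.

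So we can choose finitely many test functions whose vectors $(P_1,P_3,cP_3)$ span the whole space positively. This persists, with bounded coefficients, for $Z$ near $Z_0$. Let $D$ be the product of the $\rho_z$ that occur.

We have $x\in E(D^2)$ and $y\in E(D^3Z^3)$. For every rational $\eta>0$, formulas (2), (4), (5) and (6) give
$$Q_2(h)+\Psi(P_1,P_3,cP_3)\le\eta[Z^3]_2+C_\eta\|D^7\|,\tag{7}$$
where
$$6\Psi(P_1,P_3,P)=\lambda_0(P_3/Z^3)+(2\lambda_1-\lambda_0)(P_1/Z)-2\lambda_3(P/Z^3).$$

Add the inequalities (7) with weights between $1$ and $C$, chosen so that the arguments of $\Psi$ cancel. Since the $P_3$ span, we also have $[Z^3]_2\le C\bigl(\sum Q_2(h)+\|D^7\|\bigr)$. Taking $\eta$ small, we get $[Z^3]_2\le C\|D^7\|$.

Now (7) bounds $\Psi$ from above on a positively spanning set, hence in absolute value on bounded sets. Therefore
$$[Z]_2+|Z|_0+|Z|_1+|Z|_3\le C\|D^7\|.$$

*(ii) Poles at $Z$.* Apply (i) to $Z_0^4$. Then take $r=v/Z$ with $\deg v=\deg Z$, and let $P_2/Z^2$ be the polar part of $r^2$ at the roots of $Z$. Choose finitely many $v$ for which the $cP_2$ span positively, and enlarge $D$ accordingly.

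Here $x\in E(D^2Z^2)$ and $y\in E(D^3)$, so that
$$Q_1(g)+\tfrac12\lambda_2(cP_2/Z^2)\le\eta[Z^2]_1+C_\eta\|D^7\|.$$
The same argument bounds $[Z]_1$ and $|Z|_2$. ∎

### 2.4 Passage to real values

Apply the lemma to $Z_0=(1+t^2)^7$. We obtain a denominator $D_0$ and a disc $\Delta_0$ around $i$ such that $\|\rho_z^7\|\le C\|D_0^7\|$ for $z\in\Delta_0$. A second application, with the disc $\Delta_0$, together with partial fractions, gives
$$\|Z\|\le C\|D_0^7\|\quad\text{for every denominator }Z\text{, locally uniformly in }Z.\tag{8}$$

Put
$$N=\|D_0^7\|+\Phi(T_0)+\sum_{j=2}^{14}(Q_1+Q_2)\Bigl(\frac{t^j}{1+t^2}\Bigr)+\sum_{j=1}^{12}\bigl(|\lambda_0(t^j)|+|\lambda_1(t^j)|\bigr).$$
By (2), $N>0$. On the elements $a\in\Lambda$ with $|a|$ bounded by a multiple of $N$, the map
$$a\mapsto\inf\{s\in\mathbb Q:a\le sN\}$$
is real-valued, linear and nondecreasing. From now on we compose all our forms with this map, so that $N=1$.

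Call a function *moderate* if it has no real pole and is $O(t^{12})$ at infinity. The following are now real-valued:

- $\mu$, and $\lambda$ on $\mathcal A^4$;
- $\lambda_0$ and $\lambda_1$ on moderate functions;
- $Q_1$ and $Q_2$ on moderate functions in $\mathfrak m^2$;
- by (4), $\Phi$ on exact tensors made of bounded functions.

We show that every term of $N$ vanishes.

### 2.5 The contradiction

Let $\mathfrak b=\mathfrak m\cap\mathcal A$ and $e=t/(1+t^2)$. The identity $F=e\cdot(F/t)+te\cdot F$ shows that $\mathfrak b^j=\mathfrak m^j\cap\mathcal A$. By polarization, this space is spanned by the $j$-th powers of elements of $\mathfrak b$.

**(i) Small letters.** Take $r=1+af$, where $f\in\mathfrak b\cap E(D)$ and $a$ is a small rational of either sign. Then
$$\ell(r)=a(f,f)+a^2\bigl(\tfrac12f^2,-2f^2\bigr)+a^3\bigl(0,\tfrac{10}3f^3\bigr)+\cdots$$
The denominator $Z_a=rD$ tends to $D$. The fifth-order remainders of $r^{-1}$ and $r^{-3}$ are $a^5$ times elements of $E(D^5Z_a^3)$ with bounded numerators. By (4), (6) and (8), the first inequality of (2) can therefore be expanded in powers of $a$, with error $O(a^5)$.

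The first three orders give successively
$$\mu=0,\qquad\Phi(f,f)=0,\qquad\langle(f,f),(0,f^2)\rangle=0\qquad(f\in\mathfrak b).\tag{9}$$
Replace $f$ by $f+\epsilon f^2$ in the last identity, and use $\Phi(f^2,f^2)=0$. We obtain
$$\langle(f,f),(0,f^3)\rangle=-\tfrac12\langle(f^2,f^2),(0,f^2)\rangle=\tfrac14\bigl(Q_1(f^2)-Q_2(f^2)\bigr).$$
The coefficient of $a^4$ is then
$$\Phi\bigl(\tfrac12f^2,-2f^2\bigr)+\tfrac{20}3\langle(f,f),(0,f^3)\rangle=\tfrac{35}{12}Q_1(f^2)+\tfrac{10}3Q_2(f^2).$$
It must be nonpositive, so $Q_1=Q_2=0$ on $\mathfrak b^2$.

Letting $\kappa\to0$ in (3), we see that $R(g,h)=0$ whenever $g$ is moderate and $h$, $uh$, $tu'h$ are bounded. For $f\in\mathfrak b^2$, the last two identities of (9) now read
$$(\lambda_0+\lambda_1/2)(f^2)=0,\qquad(\lambda_0+\lambda_1/3)(f^3)=0.$$
Hence $\lambda_0=\lambda_1=0$ on $\mathfrak b^6$.

**(ii) Large letters.** Let $\varphi\in\mathcal A$ have a positive lower bound on $\mathbb R$. For each $j\ge1$, the powers $\varphi^j$ of such functions span $\mathcal A$. Note also that a moderate $F$ differs from an element of $t^{12}\mathcal A$ by the bounded function $F/(1+t^{12})$.

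Take $r=1+Lt^6\varphi$ and let $L\to+\infty$ through rationals. The function $y$ is bounded and differs by $O(t^{-18})$ from its value $y_1$ for $L=1$. So $R(x,y)=R(x,y_1)=O(L^2)$, and (2) becomes
$$Q_1(x)+2R(x,y_1)+\tfrac13(\lambda_0+\lambda_1)(x)\le0,\qquad x=Lt^6\varphi+\tfrac12L^2t^{12}\varphi^2.$$
It follows that $Q_1(t^{12}\varphi^2)=0$, so $Q_1$ vanishes on all moderate functions in $\mathfrak m^2$. By (3) with $\kappa\to\infty$, the term $R$ vanishes here and in all that follows. The same inequality then gives
$$(\lambda_0+\lambda_1)(t^{12}\varphi^2)\le0.$$

Next take $r=(1+Lt^4\varphi)^{-1}$. Now $x$ is bounded and, modulo $\mathfrak b^6$, linear in $L$. We obtain
$$Q_2(y)+\tfrac16L^3\lambda_0(t^{12}\varphi^3)+O(L^2)\le0,\qquad 3y=1-(1+Lt^4\varphi)^3.$$
So $Q_2$ also vanishes on the moderate functions in $\mathfrak m^2$, and $\lambda_0(t^{12}\varphi^3)\le0$.

Finally, $\Phi(t^6\varphi,t^6\varphi)\ge0$ gives $(2\lambda_0+\lambda_1)(t^{12}\varphi^2)\ge0$.

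All three inequalities apply to $t^{12}\varphi^6$, and together they force $\lambda_0=\lambda_1=0$ on $t^{12}\mathcal A$. Consequently $\Phi(f,f)=0$ for every $f\in\mathfrak m^3$ that has no real pole and is $O(t^6)$. Each of $t,t^2,t^3$ is the sum of such a function and an element of $\mathfrak b$. As $f\mapsto\Phi(f,f)$ is nonnegative, we get $\Phi(T_0)=0$.

**(iii) The linear part.** By (4) and (9), $\lambda$ vanishes on the vectors
$$(f^2,f^2/2,cf,cf),\qquad(f^3,f^3/3,0,cf^2),\qquad\text{where } f\in\mathfrak b,\ c=f'(0).$$
We check that these vectors span $\mathcal J\cap\mathcal A^4$.

Let $(F_0,\dots,F_3)$ belong to this space. Then $F_2\in\mathfrak b$ and $F_3-F_2\in\mathfrak b^2$, so by subtracting such vectors we may assume $F_2=F_3=0$. In that case $F_0=\sum gh$ and $F_1'=\sum g'h$ with $g,h\in\mathfrak m^2$. Hence $F_0\in\mathfrak b^4$ and $F_1-F_0/2\in\mathfrak b^5$.

Taking $f\in\mathfrak b^2$ yields all $(F,F/2,0,0)$ with $F\in\mathfrak b^4$, and all $(0,F,0,0)$ with $F\in\mathfrak b^6$. Polarizing the second vector at $(e,e,e^3)$ and at $(e,e^2,e^2)$ yields $(3e^5,e^5,0,2e^4)$ and $(3e^5,e^5,0,e^4)$. These supply the one missing vector, $(0,e^5,0,0)$.

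Thus $\lambda=0$ on $\mathcal A^4$. By (ii), $\lambda_0=\lambda_1=0$ on all moderate functions. Every term of $N$ is zero, although $N=1$. This proves Proposition 1. ∎

**Remark.** The expression $x'y-xy'$ vanishes on elementary tensors. By (5), every letter satisfies $x-y=2xy+\int_0^tx'y$. The letters $(x_e,y_e)$ of Proposition 1 therefore satisfy
$$\sum k_e(x_e-y_e)=\tfrac52\sum k_ex_ey_e.\tag{10}$$

## 3. Proof of the theorem

### 3.1 A matrix model

Take variables $\xi=(\gamma,u_0,u_*,(u_{ab})_{1\le a<b\le k})$. Let $\mathfrak M$ be the ideal of rational functions of $\xi$ over $\mathbb Q$ that are regular and vanish at the origin.

Let $\mathcal L$ be the list of all nonzero linear forms with coefficients in $\{-1,0,1\}$, the form $u_0$ being listed twice. The first three powers of these forms span the homogeneous polynomials of degrees $1$, $2$ and $3$. Moreover
$$\sum_{t\in\mathcal L}t=u_0,\qquad\sum_{t\in\mathcal L}t^2=\sigma|\xi|^2+u_0^2\quad\text{for some }\sigma>0.$$

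Clear denominators in Proposition 1, so that the $k_e$ become integers. List the distances $r_e\circ t$, for $t\in\mathcal L$, with multiplicities $k_e$. We call them $r_j$ and write $\ell_j=\ell(r_j)=(x_j,y_j)$.

A *block* is a pair $(G,S)$ of symmetric $\nu\times\nu$ matrices with $\operatorname{tr}G=\operatorname{tr}S=\nu\gamma$. Its moment is, by definition, that of the matrix of pairs $(\gamma I-G,\ S-\gamma I)$.

For $t\in\mathcal L$ and $g,h,g_1,h_1\in\mathfrak M^2$, consider
$$G=(2\gamma+g)\begin{pmatrix}1&t\\t&t^2\end{pmatrix}\oplus\bigl(2\gamma(1-t^2)+g_1\bigr)\oplus0,$$
$$S=(2\gamma-h)\begin{pmatrix}t^2&-t\\-t&1\end{pmatrix}\oplus0\oplus\bigl(2\gamma(1-t^2)+h_1\bigr).$$
The direct sum of this pair with the pair defined by $-g,-h,-g_1,-h_1$ is a block of size $8$ with $SG=0$. Its moment is
$$T_t+2\bigl(K_t(g,h)+(g_1,0)^2+(0,h_1)^2\bigr),$$
where, with $d=\gamma t^2$,
$$T_t=8(\gamma-d,\gamma-d)^2-8(d,d)^2+16(\gamma t,\gamma t)^2+16(d,0)^2+16(0,d)^2.$$

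Substitute each $t\in\mathcal L$ in Proposition 1 and add. The copies of $T_0$ give a positive definite tensor on each of the three spaces $\{(f,f)\}$, $\{(g,0)\}$, $\{(0,h)\}$, where $f\in\mathfrak M$ and $g,h\in\mathfrak M^2$ are polynomials of degree at most $3$. For a small rational $\varepsilon>0$ we can therefore write
$$\sum_j\ell_j^2=\sum_i(f_i,f_i)^2+\varepsilon\sum_{t\in\mathcal L}T_t+\varepsilon(0,\gamma^2)^2+\Theta.\tag{11}$$
Here $f_i\in\mathfrak M$, and $\Theta$ is a nonnegative rational combination of tensors $(g,0)^2$, $(0,h)^2$, $K_t(g,h)$ with $g,h\in\mathfrak M^2$. We have used that positive rationals are sums of rational squares.

Evaluating the expression $xy$ on (11) gives $\sum x_jy_j=\sum f_i^2+8|\mathcal L|\varepsilon\gamma^2$. Let $A$ be a large integer, put $W=A^2+8|\mathcal L|\varepsilon$, and impose
$$\sum x_j=0,\qquad\sum x_jy_j=W\gamma^2.\tag{12}$$
The second equation says that $\sum f_i^2=A^2\gamma^2$.

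Put $u=\gamma\bar u$, and divide the two equations by $\gamma$ and $\gamma^2$ respectively. At $\gamma=0$ they become
$$\bar u_0=0,\qquad\Bigl(\sum k_er_e'(0)^2\Bigr)\bigl(\sigma(1+|\bar u|^2)+\bar u_0^2\bigr)=W.$$
For $A$ large, there is a solution with all $\bar u_{ab}=0$ and $\bar u_*>0$. The implicit function theorem then solves (12) for $u_0$ and $u_*$, analytically on a set
$$\Omega=\{0<\gamma<\gamma_0,\ |u_{ab}|<\gamma_0\gamma\},$$
with $|\xi|=O(\gamma)$. From now on all functions are restricted to $\Omega$. By (10), $\sum y_j=-\frac52W\gamma^2$.

Choose an odd prime $p$, larger than the number of letters and so large that $\varepsilon'=25W^2/(4p)\le\varepsilon$. Complete the list to $r_0,\dots,r_{p-1}$ with copies of the constant distance $1$. The mean letter $\bar\ell$ satisfies $p\bar\ell^{\,2}=\varepsilon'(0,\gamma^2)^2$.

We now write $\sum(\ell_j-\bar\ell)^2$ as a positive rational combination of moments of blocks.

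- The terms of $\Theta+(\varepsilon-\varepsilon')(0,\gamma^2)^2$ come from blocks of size $8$. Multiplying their data $g,h,g_1,h_1$ by a large integer makes their weights as small as we wish. We add blocks with zero data until the total weight for each $t$ is $\varepsilon$.
- For the first sum in (11), take anticommuting, traceless, symmetric integer matrices $E_i$ of some size $\nu$, with $E_i^2=I$ (tensor products of real Pauli matrices). Put $F=A^{-1}\sum f_iE_i$, and give the weight $A^2/\nu$ to the block $(\gamma I-F,\ \gamma I+F)$. On $\Omega$ we have $F^2=\gamma^2I$.

Take the direct sum of these blocks, with multiplicities proportional to their weights, and decrease $\gamma_0$ if necessary. We get $(G,S)$ such that
$$G\ge0,\qquad SG=0\qquad\text{on }\Omega.\tag{13}$$
The matrix $P=(\gamma I-G,\ S-\gamma I)$ has trace zero, and its moment is a positive multiple of $\sum(\ell_j-\bar\ell)^2$.

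### 3.2 Realization by letters

Let $\zeta=e^{2\pi i/p}$. A *word* is an element $\sum_{j\in\mathbb Z/p}\ell_{\pi(j)}\zeta^j$, where $\pi$ is a permutation. The set of words is stable under complex conjugation and under multiplication by $\zeta$.

**Proposition 2.** *Let $\ell_0,\dots,\ell_{p-1}$ belong to a $\mathbb Q$-vector space $V$. Let $P\ne0$ be a symmetric matrix over $V$, of trace zero, whose moment is a positive multiple of $\sum(\ell_j-\bar\ell)^2$. For arbitrarily large rationals $\beta$ there is a Hermitian matrix $M$ over $V\otimes\mathbb Q(\zeta)$, with zero diagonal, such that:*

*(a) every nonzero entry of $M$ is a word;*

*(b) every Galois conjugate of $M$ is unitarily similar to $\beta(P\oplus\dots\oplus P)$;*

*(c) for $1\le a<b\le k$, the entry $M_{ab}$ is a word with an arbitrarily prescribed value of $\pi(0)$.*

We use two classical results.

- **Seberry** [Se]: for every positive integer $m$, a Hadamard matrix of order $2^sm$ exists for all large $s$.
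- **Wilson** [Wi]: fix $m$ and $\nu$, let $q\equiv1\pmod m$ be a large enough prime power, and let $Y\subset\mathbb F_q^*$ be the group of $m$-th powers. For any cosets $C_{ii'}$ of $Y$, $1\le i<i'\le\nu$, there are $a_1,\dots,a_\nu\in\mathbb F_q$ with $a_{i'}-a_i\in C_{ii'}$.

**Proof.** We repeatedly replace a matrix $M$ by $b\,U(M\oplus\dots\oplus M)U^*$. Here $b$ is a positive rational, and $U$ is a square matrix over $\mathbb Q(\zeta)$ such that $UU^*$ is a positive rational scalar. Complex conjugation commutes with the Galois group, so every matrix derived from $P$ in this way satisfies (b) for some $\beta$.

**(i) The diagonal.** After taking copies, we may assume that the size $\nu$ of $P$ is the order of a Hadamard matrix $H$. Transform $P\otimes I_\nu$ by
$$U_{(a,b),(i,j)}=H_{ai}\,\delta_{j,i+b},$$
with indices modulo $\nu$. All diagonal entries become $\operatorname{tr}P=0$, and the moment changes only by a positive factor. Then take the direct sum of the conjugates of this matrix by all diagonal matrices of $p$-th roots of unity.

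The nonzero entries of a matrix with zero diagonal are the edges of a graph, which we orient. The entries, taken up to sign, define a measure $\sum[M_e]$ on $V\otimes\mathbb Q(\zeta)$, considered up to a positive factor. We put $[0]=0$.

With the same orientation in all copies, the second moment of this measure over $\mathbb Q$ is at present a positive multiple of
$$\sum_j(\ell_j-\bar\ell)^2\otimes\sum_j\zeta^j\otimes\zeta^j.$$
The same holds for the sum over all $\pi$ of the corresponding words. Indeed, $\sum\zeta^j=0$, and the average of $(\ell_{\pi(j)}-\bar\ell)\otimes(\ell_{\pi(j')}-\bar\ell)$ is proportional to $\delta_{jj'}-1/p$. We shall pass from the first measure to the second by two kinds of moves.

**(ii) Scaling: $[v]\to s^{-2}[sv]$, for rational $s>0$.** Let $H$ be a Hadamard matrix of order $m$. Let $I_1,\dots,I_l$ be subsets of the vertex set, such that each vertex belongs to the same number of them. Let $U_i$ be the tensor product whose $j$-th factor is $H$ if $i\in I_j$, and the identity otherwise. Put $U=\bigoplus U_i$.

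Suppose that $d$ of the subsets separate $i$ from $i'$. Then $U_iU_{i'}^*$ has $m^d$ nonzero entries in each row, of absolute value proportional to $m^{-d/2}$.

For the list of all subsets, $d$ is the same for all pairs. Adding $\{i\}$ and $\{i'\}$ and deleting $\{i,i'\}$ increases $d$ by $2$ for that pair and changes nothing for the others. The opposite modification decreases it by $2$.

By joining such lists, we multiply any chosen entries by $m^{\mp1}$ and their weights by $m^{\pm2}$. By Seberry's theorem, the orders $m$ generate the multiplicative group $\mathbb Q_{>0}$.

**(iii) Mixing: $[v]+[v']\to\frac12[v+v']+\frac12[v-v']$.** Choose disjoint pairs of edges, which we call partners. Take a large power $m$ of $2$ and a large prime $q\equiv m+1\pmod{2m}$. Then $Y$ has odd order, so $-1\notin Y$.

Attach a coset $C_e$ to each edge, with $C_e=C_{e'}$ for partners and $C_e\ne\pm C_{e'}$ for all other pairs of edges. Wilson's theorem gives distinct $a_i$ such that $a_{i'}-a_i\in C_e$ for each oriented edge $e=(i,i')$. Choose also distinct $a_i'\in\mathbb F_{2^s}$, and put $\alpha_i=(a_i,a_i')$ in the ring $\mathbb F_q\times\mathbb F_{2^s}$. The elements of this ring are called sites.

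Take one copy of $M$ for each pair $(z,\eta)$, where $z$ is a site and $\eta\in Y\times\mathbb F_{2^s}$. Place its vertex $i$ at the site $z+\alpha_i\eta$. If $M$ has size $\nu$, each site receives $2^s\nu|Y|$ vertices. For $s$ large this is the order of a Hadamard matrix $H$.

Exactly one copy of the edge $e$ runs from $z$ to $z'$ if $z'-z\in C_e\times\mathbb F_{2^s}$, and none does otherwise. So no edge lies within a site. Two sites are joined by nothing, by one unpaired edge, or by two partners with the same orientation.

Apply $H$ at every site. An unpaired entry $v$ becomes a full block of entries $\pm v$. Two partners $v,v'$ become a block in which, by orthogonality of the columns of $H$, half of the entries are $\pm(v+v')$ and half are $\pm(v-v')$.

**(iv) The moves suffice.** By taking copies, both moves can be applied to any rational part of the weights. They are reversible, because mixing twice amounts to scaling.

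Let $\omega,\omega'$ be two finitely supported measures with positive rational weights and the same second moment. Their supports span the same space. A function on this space whose integral is invariant under mixing satisfies the parallelogram law, so it is a quadratic form. By duality, $\omega-\omega'$ is a finite rational combination of moves.

Any vector of the space can be brought into the support by moves that use only small parts of the weights. Consider the finite set consisting of:

- the moves that express $\omega-\omega'$;
- moves that, starting from $\omega$, produce all the vectors of those moves and the support of $\omega'$;
- moves that, starting from $\omega'$, produce the support of $\omega$.

Using this set alone, both $\omega$ and $\omega'$ can be changed into measures that charge every vector occurring in it. Their difference is still a combination of these moves. The segment joining them can then be covered in finitely many small steps, without any weight becoming negative.

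We may thus assume that all nonzero entries are words, up to sign. Apply (iii) once more, with no partners and with $q$ large. By Wilson's theorem there are $k$ sites whose differences lie in $\pm C_e\times\mathbb F_{2^s}$. The graph now contains a complete graph on $k$ vertices.

**(v) The signs.** Let $q$ be a large even power of $p$. Let $\chi$ be the quadratic character of $\mathbb F_q$, and let $\psi=\zeta^{\operatorname{Tr}}$ be its additive character. The associated Gauss sum is $\tau=\pm\sqrt q$.

For distinct $b_i\in\mathbb F_q$, let $U_i=\bigl(\psi(b_i\eta^2+2z\eta)\bigr)_{z,\eta\in\mathbb F_q}$. Then $U_iU_i^*=qI$, and for $i\ne i'$,
$$(U_iU_{i'}^*)_{zz'}=\tau\,\chi(b_i-b_{i'})\,\psi\Bigl(-\frac{(z-z')^2}{b_i-b_{i'}}\Bigr).$$
By Wilson's theorem with $m=2$, we can choose the $b_i$ so that the factors $\tau\chi(b_i-b_{i'})/\sqrt q$ correct all the signs. After division by $\sqrt q$ we obtain (a). This step multiplies $\beta$ by $\sqrt q$, so $\beta$ is as large as we wish.

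Consider finally the complete graph on $k$ vertices. Every nontrivial $\mathbb F_p$-combination of the forms $(z_a-z_b)^2/(b_a-b_b)$ is a nonzero quadratic form on $\mathbb F_q^k$. Its exponential sum therefore has modulus at most $q^{k-1/2}$. For $q$ large, every pattern of $p$-th roots of unity occurs for some $(z_1,\dots,z_k)$. Multiplication by $\zeta$ shifts $\pi$ cyclically, so (c) follows after renumbering. ∎

### 3.3 The configuration

Fix $e$ with $r_e'(0)\ne0$. Apply Proposition 2 to the matrix $P$ of 3.1, with $2\beta\gamma_0>1$. In (c), prescribe for the pair $ab$ the distance $r_e(u_{ab})$.

For each nonzero entry $M_{ii'}$, fix a permutation $\pi_{ii'}$ representing it, compatible with (c) and such that $\pi_{i'i}(j)=\pi_{ii'}(-j)$. Let $(X^{(l)},Y^{(l)})$ be the two components of the conjugate of $M$ under $\zeta\mapsto\zeta^l$, for $1\le l<p$.

The mean of the $r_j^2$ is $1$, and the mean of the $r_j^{-3}$ is
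$$w=1+\frac{15W\gamma^2}{2p}.$$
Put $\Gamma=\beta\gamma$, $s_0=w^{-2/3}$ and $s_1=(w+3\Gamma/p)^{-2/3}$. The difference $s_1-2\Gamma$ is positive for $\Gamma=0$ and negative for $\Gamma=1/2$. We fix $\gamma\in(0,\gamma_0)$ so that
$$s_1=2\Gamma.$$
The variables $u_{ab}$ remain free.

The bodies have unit mass and are indexed by the pairs $(i,j)$, where $i$ is a vertex of $M$ and $j\in\mathbb Z/p$. We prescribe the squared distance between distinct bodies $(i,j)$ and $(i',j')$ as follows:

- it is $r^2_{\pi_{ii'}(j'-j)}$ if $M_{ii'}\ne0$;
- it is $s_0$ if $M_{ii'}=0$ and $i\ne i'$;
- it is $s_1$ if $i=i'$.

Let $\mathbf G$ be the matrix with entries $s_0-r_{ab}^2$, where $a,b$ run over all bodies and $r_{aa}=0$. Let $\mathbf S$ be the operator
$$(\mathbf S\phi)_a=\sum_{b\ne a}(r_{ab}^{-3}-w)(\phi_a-\phi_b).$$
We claim that $\mathbf G\ge0$ and $\mathbf S\mathbf G=0$. Both matrices commute with the shift of $j$, so we can treat each character of $\mathbb Z/p$ separately. Note that the coefficients $r_{ab}^{-3}-w$ have row sums $3\Gamma(p-1)/p$.

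On the nontrivial character $\zeta^{lj}$ we find
$$\mathbf G=2(\Gamma I-X^{(l)}),\qquad\mathbf S=3(\Gamma I+Y^{(l)}).$$
By (b), these are simultaneously unitarily similar to sums of copies of $2\beta G$ and $3\beta S$. Here the claim is (13).

On the trivial character,
$$\mathbf S=0,\qquad\mathbf G=\bigl(s_1+p(s_0-s_1)\bigr)I-p(1-s_0)\mathbf A,$$
where $\mathbf A$ is the adjacency matrix of the graph of $M$.

To bound $\mathbf A$, look at the diagonal of the identity $(\Gamma I+Y^{(l)})(\Gamma I-X^{(l)})=0$. It reads $\sum_{i'}Y^{(l)}_{ii'}X^{(l)}_{i'i}=\Gamma^2$. Sum over $l$, and use Parseval's formula and (12). Every vertex has the same degree $\delta$, given by
$$\delta\,pW\gamma^2=(p-1)\Gamma^2.$$

By convexity, $0\le1-s_0\le\frac23(w-1)=5W\gamma^2/p$. Therefore
$$p(1-s_0)\delta<5\Gamma^2=\tfrac54s_1^2.$$
On the other hand, the mean value theorem gives
$$\frac{3s_1}{2p}=s_1^{-3/2}-s_0^{-3/2}\le\tfrac32s_1^{-5/2}(s_0-s_1),$$
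so that $p(s_0-s_1)\ge s_1^{7/2}$.

Finally, $1+s^{5/2}>\frac54s$ for all $s>0$. This is clear for $s\le4/5$, and for larger $s$ it follows from $s^{5/2}\ge\frac52s-\frac32$. So $\mathbf G$ is positive on the trivial character, and the claim is proved.

Choose vectors $\vec q_a\in\mathbb R^n$ with Gram matrix $\mathbf G/2$. They have the prescribed mutual distances, all of which are positive, and $\mathbf S\mathbf G=0$ is equation (1).

The distances between the bodies $(1,0),\dots,(k,0)$ are the $r_e(u_{ab})$. As $r_e'(0)\ne0$, they are local coordinates near $(u_{ab})=0$, where they all equal $1$. Since the constant $1$ belongs to our list, some pair of bodies stays at distance $1$. Two similar members of the family are therefore congruent, and so have the same $u_{ab}$. ∎

## 4. Continua of central configurations

Fix the family given by the theorem for $k=2$, and let $n_0$ be its number of bodies. Along it, $w$ and $s_0=w^{-2/3}$ are constant, and $|\vec q_a|^2=s_0/2$.

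**(i) One dimension for all large numbers of bodies.**

**Theorem.** *For every $n\ge n_0+2$, there is a continuum of pairwise non-similar central configurations of $n$ equal masses in $\mathbb R^{n_0+2}$.*

By 3.3, the row sums of $\mathbf G$ are all equal and do not vary along the family. The $n_0$ bodies thus stay at a common constant distance $\rho_0$ from their center of mass.

In an orthogonal plane through this center, place a concentric regular polygon of radius $\rho$ with $\nu=n-n_0$ unit masses. By itself it is central, with multiplier $\kappa\rho^{-3}$ for some $\kappa>0$. The union is central if
$$\kappa\rho^{-3}+n_0(\rho^2+\rho_0^2)^{-3/2}=n_0w+\nu(\rho^2+\rho_0^2)^{-3/2}.$$
The left side is the larger for small $\rho$ and the smaller for large $\rho$. So there is a solution, and it is the same for the whole family. ∎

**(ii) Large families, and arbitrary further masses.**

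**Theorem.** *Suppose that $n$ positive masses include $l$ disjoint groups, each consisting of $n_0$ equal masses. Then their central configurations in $\mathbb R^{n-1}$, up to similarity, contain a family of dimension $l$.*

Put independent members of the family, one for each group, in mutually orthogonal subspaces. Put each remaining body at distance $\sqrt{s_0/2}$ from the origin, in a new orthogonal direction. All new mutual distances equal $\sqrt{s_0}$, so they contribute nothing to (1). The affine span of $n$ points has dimension at most $n-1$. ∎

For $n$ equal masses this gives families of dimension $\lfloor n/n_0\rfloor$. It also shows that the set of masses for which finiteness fails has codimension at most $n_0-1$, for all $n\ge n_0$.

**(iii) Motions.** Each central configuration above is the limit shape of a homothetic total collision. The isolation hypothesis that would make the blow-up unnecessary in [C] is therefore false in large dimension.

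A central configuration $\vec q$ in $\mathbb R^d$, centered at the origin and with multiplier $\omega^2$, also gives the relative equilibrium $e^{i\omega t}\vec q$ in $\mathbb C^d$. By (i), the analogue of Smale's sixth problem has a negative answer in one fixed even dimension, for every large number of equal masses.

## 5. Related results and open problems

The main question left open is the least dimension in which a continuum exists. Our construction needs a large dimension, because the Gram matrix has large rank. It says nothing about Smale's planar problem or about configurations in $\mathbb R^3$. An explicit example of moderate size would also be welcome.

The bodies whose mutual distances vary have equal masses, so the results are compatible with generic finiteness. This is known in the plane [LL2] and in dimension $n-2$ [Mo1]. We do not know whether it holds for real configurations in every dimension. Nor do we know whether the dimension of the set of central configurations can grow faster than linearly with $n$.

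The neighbourhood $\mathcal U$ in the theorem is small. One may ask whether the regular simplex can be replaced by an arbitrary configuration, for instance a spatial one, with arbitrary masses.

Finally, nothing in the proof makes our configurations minimizers of the normalized potential. Whether the *minimal* central configurations in a given dimension can form a continuum remains open. This is the form of the question that bears on the uniqueness of action minimizers in [C].
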